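\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\re}{\mathbb{R}}
\newcommand{\ze}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\WF}{W\!F}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{\Alph{ass}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Finite Speed Propagation of Singularities for Schr\"odinger Equations with Trapped Geodesics}
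\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study singularities of solutions to Schr\"odinger equations in the trapped region. We show that they can travel at a finite speed, in a direction in which the classical flow does not move. A general lower bound for this speed is proved for long-range perturbations of the flat Laplacian. In every dimension $n\geq3$ we obtain a metric on $\re^n$, Euclidean outside a compact set, whose fundamental solution is singular up to a prescribed time and smooth afterwards. We also obtain closed real analytic Riemannian manifolds on which the Schr\"odinger equation has a positive and finite minimal time of observability, and we compute this time.
\end{abstract}

\section{Introduction}

We consider the operator
\begin{equation}\label{H}
H=-\frac12\sum_{j,k=1}^n\pa_{x_j}a_{jk}(x)\pa_{x_k}+V(x)
\end{equation}
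on $L^2(\re^n)$, with real smooth coefficients. Our standing hypothesis is that of Nakamura \cite{N}:

\begin{ass}
The matrix $(a_{jk}(x))$ is symmetric and positive definite at every point. For some $0<\mu\leq1$ and all multi-indices $\alpha$,
\[
\pa_x^\alpha(a_{jk}(x)-\delta_{jk})=O(\jap{x}^{-\mu-|\alpha|}),\qquad
\pa_x^\alpha V(x)=O(\jap{x}^{2-\mu-|\alpha|}).
\]
\end{ass}

The operator is then essentially self-adjoint on $C_0^\infty(\re^n)$. We write $u(t)=e^{-itH}u_0$, and we denote by $E(t,x,y)$ the fundamental solution, that is, the distribution kernel of $e^{-itH}$. We set
\[
k(x,\xi)=\frac12\sum_{j,k}a_{jk}(x)\xi_j\xi_k,\qquad
H_ab=\{a,b\}=\pa_\xi a\cdot\pa_xb-\pa_xa\cdot\pa_\xi b .
\]

At a point whose backward $H_k$-orbit goes to infinity, the wave front set $\WF(u(t))$ is completely described in \cite{N} by $u_0$ and the classical flow. A particle of frequency $\lambda$ has speed $\lambda$, so the resulting smoothing is instantaneous: if $u_0$ decays rapidly, such a point is regular for every $t>0$, however small. This paper is about the points that this theory leaves out. We will see that there the equation can have a time scale of its own.

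\begin{defn}
The \emph{trapped set} $K$ consists of those $(x,\xi)$, $\xi\neq0$, for which $\{\exp tH_k(x,\xi)\mid t\in\re\}$ is bounded.
\end{defn}

\begin{ass}
The set $K$ is not empty. In a conic neighborhood of $K$ there is a real smooth function $G$, homogeneous of degree $0$ in $\xi$, with $H_kG\geq0$. Let $Z=\{\rho\in K\mid H_kG(\rho)=0\}$. In a conic neighborhood of $Z$ there are finitely many real smooth functions $f_j,\tilde f_j$, homogeneous of degree $1/2$, such that for some constant $v>0$
\[
H_kG\geq\sum_j(f_j^2+\tilde f_j^2)\quad\text{near }Z,\qquad
\sum_j\{f_j,\tilde f_j\}\geq v\quad\text{on }Z.
\]
\end{ass}

We put $G_-=\min_KG$ and $G_+=\max_KG$.

\begin{thm}\label{T1}
Suppose Assumptions A and B hold, and let $\jap{x}^Nu_0\in L^2(\re^n)$ for all $N$. Then
\[
\WF(u(t))\cap K\subset\{G\geq G_-+vt\},\qquad t>0.
\]
If $|t|>(G_+-G_-)/v$, then $u(t)\in C^\infty(\re^n)$. The fundamental solution is $C^\infty$ in $(t,x,y)$ in this range of $t$.
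\end{thm}

The reason is the uncertainty principle. The velocity of the observable $G(x,D_x)$ is the first order operator $i[H,G(x,D_x)]$. Its principal symbol $H_kG$ vanishes on $Z$, so a classical particle in $Z$ need not move in the direction of $G$. But the quantization of $f_j^2+\tilde f_j^2$ is bounded below by that of $\{f_j,\tilde f_j\}$, as in Melin's inequality \cite{Me}. The quantum velocity is therefore at least $v$, at all high frequencies.

The next theorem shows that this speed is attained, and that the waiting time in Theorem~\ref{T1} is real. Recall that $-\frac12\Delta_g$, for a metric $g$ which is Euclidean outside a compact set, takes the form \eqref{H} with $V\in C_0^\infty$ after conjugation by a smooth positive function.

\begin{thm}\label{T2}
Let $n\geq3$ and $T_*>0$. There is a smooth Riemannian metric $g$ on $\re^n$, Euclidean outside a compact set, for which the fundamental solution of $H=-\frac12\Delta_g$ has the following properties:
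\begin{enumerate}
\item[(i)] $E$ is $C^\infty$ on $\{|t|>T_*\}\times\re^{2n}$;
\item[(ii)] if $|t|<T_*$, then $E(t,\cdot,\cdot)\notin L^2_{\rm loc}(\re^{2n})$.
\end{enumerate}
\end{thm}

The trapped set of this metric contains a family of linearly stable closed geodesics. In the directions transversal to them a wave sees a strong magnetic field. Its zero-point energy makes it drift along the family, at speed $1/2$ or more, until it reaches the end and escapes. For $n=3$ we exhibit a solution whose singular support moves at exactly this speed (Remark~\ref{moving}).

The same mechanism settles a basic question about closed manifolds. Let $(M,g)$ be a closed Riemannian manifold, $H=-\frac12\Delta_g$, and let $\omega\subset M$ be open. The equation is \emph{observable from $\omega$ in time $T$} if there is $C$ such that
\begin{equation}\label{obs}
\norm{u_0}_{L^2(M)}^2\leq C\int_0^T\norm{e^{-itH}u_0}_{L^2(\omega)}^2\,dt,\qquad u_0\in L^2(M).
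\end{equation}
By duality this is the same as exact controllability from $\omega$ in time $T$. We call the infimum of such $T$ the \emph{minimal time} of $\omega$. The question is whether the minimal time is always $0$ or $\infty$.

Let $\pi:M\to\Sigma$ be a principal $\re/2\pi\ze$-bundle over a closed connected oriented Riemannian surface, and let $\vartheta$ be a connection form. We give $M$ the Kaluza--Klein metric, and define $B\in C^\infty(\Sigma)$ and a vector field $X$ on $\{B\neq0\}$ by
\[
g=\pi^*g_\Sigma+\vartheta^2,\qquad d\vartheta=\pi^*(B\,d{\rm vol}),\qquad X=\frac{J\nabla B}{2|B|}.
\]
Here $J$ is the rotation by $\pi/2$. The fibers of $\pi$ are closed geodesics.

\begin{thm}\label{T3}
Let $F\neq\Sigma$ be a nonempty closed subset of $\Sigma$ on which $B\neq0$, and let $\omega=\pi^{-1}(\Sigma\setminus F)$. Suppose that every geodesic of $M$ other than the fibers meets $\omega$. Let $T_+$ be the supremum of the lengths of the time intervals during which an integral curve of $X$ stays in $F$. Define $T_-$ in the same way with the interior of $F$. Then \eqref{obs} holds for $T>T_+$ and fails for $T<T_-$.
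\end{thm}

\begin{cor}\label{C}
{\rm (i)} Whenever $B$ is not constant, there is an open set $\omega\subset M$ whose minimal time is positive and finite.

{\rm (ii)} Let $n\geq3$, $\e\neq0$, $0<a<b<\pi/2$ and $0<d-c<2\pi$. On the torus $(\re/2\pi\ze)^n$, with coordinates $(x,y,\theta,z)$ and $z\in(\re/2\pi\ze)^{n-3}$, let
\[
g=dx^2+dy^2+(d\theta+\e\sin x\,dy)^2+|dz|^2,\qquad
\omega=\{(x,y)\notin[a,b]\times[c,d]\}.
\]
Then the minimal time of $\omega$ is $2(d-c)\cot a$.
\end{cor}

For $\e=0$ the minimal time of every nonempty open set is $0$ (Jaffard \cite{J} for $n=2$; see \cite{AM} for all $n$). Thus an arbitrarily small analytic change of the flat metric creates a waiting time, and that time does not depend on the size of the change.

For nontrapping metrics, smoothness of the fundamental solution and its microlocal form are due to Kapitanski and Safarov \cite{KS} and to Craig, Kappeler and Strauss \cite{CKS}. Characterizations of the wave front set were given by Hassell and Wunsch \cite{HW} and Nakamura \cite{N}; see Fujii and Ito \cite{FI} for space-time singularities. Doi \cite{D1} showed that a trapped geodesic destroys the local gain of half a derivative. Weaker gains survive under unstable trapping (Burq \cite{B}, Nonnenmacher and Zworski \cite{NZ}, Christianson and Wunsch \cite{CW}). The work closest to Theorems~\ref{T1} and \ref{T2} is that of Taira \cite{T}. He proved that the fundamental solution is smooth under mild trapping conditions, and he gave a compactly supported perturbation for which it is not smooth. To our knowledge, a transition between these two behaviors at a positive time has not been found before.

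Lebeau \cite{L} proved \eqref{obs} for every $T>0$ when all geodesics meet $\omega$. It also holds for every $T>0$ and every nonempty open $\omega$ on flat tori, and on Anosov surfaces \cite{DJN}. The general resolvent criterion of Burq and Zworski \cite{BZ} and Miller \cite{Mi} gives \eqref{obs} only for large $T$; see the survey \cite{La}. We know of no earlier closed Riemannian manifold on which a large $T$ is really needed.

On the other hand, positive minimal times are known for degenerate operators. They were found by Burq and Sun \cite{BS} for the Grushin operator, and by Fermanian Kammerer and Letrouit \cite{FL} for quotients of groups of Heisenberg type. They reflect the transport behavior noticed by Bahouri, G\'erard and Xu \cite{BGX}. Our examples owe much to these works. The Laplacians we use are locally sums of a contact sub-Laplacian and the square of a Killing field, and the slow motion comes from the first summand. The drift $X$ is the classical drift of a guiding center. For its quantum theory see Raymond and V\~u Ng\d{o}c \cite{RV}, Boil and V\~u Ng\d{o}c \cite{BV}, and Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT}. We prove what we need about it directly.

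We do not describe $\WF(u(t))$ on an arbitrary trapped set, and we do not know whether Theorem~\ref{T2} or Corollary~\ref{C} has an analogue for $n=2$.

Section~2 deals with the classical flow: we construct escape functions and the metric of Theorem~\ref{T2}. The theorems are proved in Section~3. A commutator computation is placed in the Appendix.

We write $\Op(a)$ for the Weyl quantization of $a(x,h\xi)$, $0<h\leq1$, and $S(1)$ for the class of symbols bounded with all their derivatives. Remainders $O(h^N)$ of operators refer to the norm on $L^2$. Besides the usual calculus \cite{Zw}, we use the Fefferman--Phong inequality \cite[Theorem~18.6.8]{Ho}: if $a\geq0$ is bounded in $S(1)$, then $\Op(a)\geq-Ch^2$.

\section{Hamilton flows and escape functions}

\subsection{A global escape function}

We work on $S=\{k=1/2\}$, and extend functions on $S$ homogeneously of degree $0$. Let $C_b^\infty(S)$ be the space of functions that are bounded on $S$ with all their derivatives. In this subsection $r=|x|$, and a dot denotes $H_k$. Assumption~A gives, on $S$,
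\begin{equation}\label{conv}
r\ddot r+\dot r^2=1+O(r^{-\mu}),\qquad \dot r^2\leq1+O(r^{-\mu})
\end{equation}
(cf.\ the proof of \cite[Proposition~2.1]{N}). So if $R_0$ is large, $r^2$ is uniformly convex along orbits in $\{r\geq R_0\}$. Hence $K$ is the set of points whose orbit stays in $\{r\leq R_0\}$, and $K\cap S$ is compact.

The next lemma combines constructions of Doi \cite{D2} and of G\'erard and Sj\"ostrand \cite{GS}.

\begin{lem}\label{Gstar}
There is $G_*\in C_b^\infty(S)$ such that $G_*=0$ on $K$ and $H_kG_*>0$ on $S\setminus K$.
\end{lem}

\begin{proof}
Let $\psi(r)$ be smooth and nondecreasing, zero for $r\leq R_0$, positive for $r>R_0$, and equal to $1$ for large $r$. Put $G_\infty=\psi(r)(2-r^{-\mu/2})\dot r\in C_b^\infty(S)$. By \eqref{conv},
\[
H_kG_\infty\geq\psi(r)\Bigl[\frac\mu2r^{-1-\mu/2}\dot r^2+\frac{2-r^{-\mu/2}}{r}\bigl(1-\dot r^2-Cr^{-\mu}\bigr)\Bigr].
\]
If $\dot r^2\leq1/2$, the second term in the bracket is positive. Otherwise the bracket is at least $\frac\mu4r^{-1-\mu/2}-C'r^{-1-\mu}$. Thus $H_kG_\infty>0$ for $r>R_0$, if $R_0$ is large.

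Let $\rho\in S\setminus K$ with $r(\rho)\leq R_0$. Its orbit is not periodic, and $r>R_0+2$ at $\exp\tau H_k(\rho)$ for some $\tau\neq0$. Take a thin flow box around this piece of orbit, disjoint from $K$, with coordinates $(s,\rho')$ in which $H_k=\pa_s$ and $\rho=(0,0)$. In the box put $G_\rho=\alpha(s)\beta(\rho')$. Here $\alpha$ and $\beta$ have compact support, $\beta\geq0$, $\beta(0)>0$, $\alpha'(0)>0$, and $\alpha'\geq0$ outside a small neighborhood of $\tau$. Then $H_kG_\rho$ is negative only in a bounded part of $\{r>R_0+1\}$. For large $C_\rho$, the function $G_\rho+C_\rho G_\infty$ is therefore nondecreasing along the flow. It vanishes on $K$, and its derivative is positive at $\rho$.

Countably many of these functions, together with $G_\infty$, have positivity sets of $H_k$-derivatives that cover $S\setminus K$. We add them with positive coefficients, so small that the series converges in $C_b^\infty(S)$.
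\end{proof}

\begin{prop}\label{G1}
Suppose Assumptions A and B hold, and let $\e>0$. There is $G_1\in C_b^\infty(S)$ with the following properties: $G_1=G$ on $K$; $G_--\e<G_1<G_++\e$; $H_kG_1>0$ outside $Z$; and $H_kG_1\geq H_kG$ near $K$.
\end{prop}

\begin{proof}
Let $\chi_0\in C_0^\infty(S)$ be nonnegative, equal to $1$ near $K$, and supported where $H_kG\geq0$. The support of $H_k\chi_0$ is compact and disjoint from $K$. So for large $C$ the function $G_2=\chi_0G+CG_*$ has all the required properties except the two-sided bound. Take $G_1=\Theta(G_2)$, where $\Theta'>0$, $\Theta(s)=s$ near $[G_-,G_+]$, and the range of $\Theta$ lies in $(G_--\e,G_++\e)$.
\end{proof}

\subsection{A metric with a family of stable closed geodesics}\label{metric}

Fix $\ell>0$. On $\re^n=\re^2\times\re\times\re^{n-3}$ we use coordinates $(r,\theta,y,z)$, where $(r,\theta)$ are now polar coordinates on $\re^2$. The dual variables are $(\xi_r,\sigma,\eta,\zeta)$. For $n=3$, all terms involving $z$ are omitted. Let
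\[
P=\{(r,y,z)\mid1\leq r\leq3,\ |y|\leq\ell,\ |z|\leq1\}.
\]
Choose $p=p_1(r)+p_2(y)+p_3(z)$ with smooth $p_j\geq0$, such that $P$ is the zero set of $p$. Then $p$ vanishes to infinite order on $P$. Choose $\chi=\chi_1(r)\chi_2(y,z)$ with compact support in $\{r>0\}$, such that $0\leq\chi_j\leq1$ and $\chi=1$ near $P$. We take $\chi_1$ nondecreasing for $r\leq1$ and nonincreasing for $r\geq3$. For small $\kappa,\e>0$ we set
\begin{gather*}
W_1=\frac14+\kappa|z|^2-\kappa\int_2^rp(s,y,z)\,ds,\qquad
W=\chi W_1+(1-\chi)r^{-2},\qquad A=\e\chi e^{-r},\\
g=dr^2+dy^2+|dz|^2+W^{-1}(d\theta+A\,dy)^2 .
\end{gather*}
We have
\[
\pa_rW=-\kappa\chi p-2(1-\chi)r^{-3}+(\pa_r\chi)(W_1-r^{-2}).
\]
If $\kappa$ is small, then $W>0$ and the last term is nonpositive. We fix such a $\kappa$. Then
\begin{equation}\label{Wprop}
\pa_rW\leq0,\ \text{with equality exactly on }P .
\end{equation}
On $P$ we have $W=\frac14+\kappa|z|^2$, and $\pa_rW$ and $\pa_yW$ vanish to infinite order. The metric $g$ is Euclidean near the axis $r=0$ and outside a compact set. Its kinetic energy is
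\[
k=\tfrac12\bigl(\xi_r^2+w^2+|\zeta|^2+W\sigma^2\bigr),\qquad w=\eta-\sigma A,
\]
and $\sigma$ is conserved. The circles over $P\cap\{z=0\}$ are closed geodesics, so $K\neq\emptyset$.

\begin{prop}\label{example}
Let $\e>0$ be sufficiently small. Then, for every $v<1/2$, Assumption~B holds with a function $G$ such that $|G|\leq\ell$ on $K$.
\end{prop}

\begin{proof}
First let $\e=0$. Geodesics with $\sigma=0$ are straight lines. If $\sigma\neq0$, then $\ddot r=-\frac12\sigma^2\pa_rW\geq0$. On a trapped geodesic $r$ is therefore constant, and the geodesic lies over $P$ by \eqref{Wprop}.

The sets $K\cap S$, for small $\e$, stay in a fixed compact set. Their limit points as $\e\to0$ are trapped for $\e=0$. Hence, for small $\e$, the set $K$ lies in the open set where $\sigma\neq0$ and $\chi=1$ identically. We fix such an $\e$ and work in this open set. There $A=\e e^{-r}$, and the Hamilton equations give
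\begin{equation}\label{Ham}
\dot r=\xi_r,\quad\dot y=w,\quad
\dot\xi_r=-\sigma Aw-\tfrac12\sigma^2\pa_rW,\quad
\dot w=\sigma A\xi_r-\tfrac12\sigma^2\pa_yW .
\end{equation}
Put
\[
G_0=(\sgn\sigma)\,y+\frac{\xi_r}{|\sigma|A},\qquad
\phi=\frac{\xi_r}{\sqrt{|\sigma|A}},\qquad
\tilde\phi=\frac{(\sgn\sigma)\,w}{\sqrt{|\sigma|A}}.
\]
From \eqref{Ham} we obtain
\[
H_kG_0=\phi^2-\frac{|\sigma|}{2A}\pa_rW\geq\phi^2 .
\]

We now average over many gyrations. Let $\varphi_s=\exp\bigl((s/|\sigma|)H_k\bigr)$. This map is homogeneous, and it commutes with the flow. For a large number $\tau$ we define, in a conic neighborhood of $K$,
\[
G=\frac1\tau\int_0^\tau G_0\circ\varphi_s\,ds,\qquad\text{so that}\qquad
H_kG\geq\frac1\tau\int_0^\tau(\phi\circ\varphi_s)^2\,ds\geq0 .
\]
If $\rho\in Z$, then $\xi_r=\pa_rW=0$ at $\varphi_s(\rho)$ for $0\leq s\leq\tau$. This arc lies over $P$, and $w=0$ on it by \eqref{Ham}. So $r$ and $y$ are constant on the arc, and $G(\rho)=\pm y\in[-\ell,\ell]$. On any orbit in $K$ the function $G$ is monotone, so the limit sets of the orbit lie in $Z$. It follows that $|G|\leq\ell$ on $K$.

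Along the arc just considered, \eqref{Ham} gives $H_k\phi=-|\sigma|A\tilde\phi$ and $H_k\tilde\phi=|\sigma|A\phi$, up to terms that vanish to second order. Hence, on $Z$,
\begin{equation}\label{rot}
d(\phi\circ\varphi_s)=\cos(As)\,d\phi-\sin(As)\,d\tilde\phi,\qquad
\{\phi,\tilde\phi\}=1 .
\end{equation}
With $A$ evaluated at the initial point, let
\[
f=\frac{c_\tau\sqrt2}{\tau}\int_0^\tau\cos(As)\,\phi\circ\varphi_s\,ds,\qquad
\tilde f=-\frac{c_\tau\sqrt2}{\tau}\int_0^\tau\sin(As)\,\phi\circ\varphi_s\,ds .
\]
The Gram matrix of $\sqrt2\cos(As)$ and $\sqrt2\sin(As)$ in $L^2([0,\tau],ds/\tau)$ is $I+O(1/\tau)$. By Bessel's inequality, we can choose the constant $c_\tau=1-O(1/\tau)$ so that $f^2+\tilde f^2\leq H_kG$. By \eqref{rot}, $\{f,\tilde f\}=\frac12+O(1/\tau)$ on $Z$. It remains to take $\tau$ large.
\end{proof}

\section{Proof of main theorems}

\subsection{Proof of Theorem~\ref{T1}}

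Complex conjugation reverses time, so we consider only $t\in[0,T]$, with $T$ fixed. Fix $0<v'<v$ and $\e>0$. Let $G_1$ be given by Proposition~\ref{G1}, and set $c_0=G_--2\e$.

Choose $R>R_0+1$ such that $H_k(x\cdot\xi)\geq k$ for $|x|\geq R$. Let $\chi\in C_0^\infty(\{|x|<2R\})$ equal $1$ on $\{|x|\leq R\}$. Put $C_1=8v$ and $C_2=\sup_{k\leq2}|\pa_\xi k|$. Let $\Psi$ be smooth and nondecreasing, with $\Psi(s)=0$ for $s\leq C_2T+2$ and $\Psi(s)=s^2$ for large $s$. On $\{1/8\leq k\leq2\}$ we define
\begin{align*}
\Phi(t,x,\xi)&=G_1-v't+C_1h(1-\chi)\,x\cdot\xi+\Psi(\jap{hx}+C_2t),\\
q&=(\pa_t+h^{-1}H_k)\Phi .
\end{align*}
The growth of $\Psi$ implies $\jap{hx}\leq C_3$ on $\{\Phi\leq c_0\}$, for some constant $C_3$. On the set
\[
\mathcal W=\{1/8\leq k\leq2,\ \jap{hx}\leq C_3+1\},
\]
all derivatives of $\Phi$ and of $hq$ are bounded uniformly in $h$.

\begin{lem}\label{melin}
For small $h$ there is a real symbol $\tilde q(t)$, with $h\tilde q$ bounded in $S(1)$, such that $\tilde q=q$ near $\{1/4\leq k\leq1,\ \jap{hx}\leq C_3\}$ and $\Op(\tilde q)\geq-Ch$.
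\end{lem}

\begin{proof}
Let $\chi_1\in C_0^\infty(\{|x|<R,\ \xi\neq0\})$ satisfy $0\leq\chi_1\leq1$ and equal $1$ on $Z\cap\{1/8\leq k\leq2\}$. We take its support so small that $H_kG_1\geq\sum(f_j^2+\tilde f_j^2)$ and $\sum\{f_j,\tilde f_j\}>v'$ on it. Write $\phi_j=\chi_1f_j$ and $\tilde\phi_j=\chi_1\tilde f_j$, and set
\[
q_0=\sum_j\Bigl(h^{-1}(\phi_j^2+\tilde\phi_j^2)-\{\phi_j,\tilde\phi_j\}\Bigr).
\]
Then
\[
\Op(q_0)=h^{-1}\sum_j\Op(\phi_j-i\tilde\phi_j)^*\Op(\phi_j-i\tilde\phi_j)+O(h)\geq-Ch .
\]

We claim that $q\geq q_0$ on $\mathcal W$. The term $\Psi$ contributes a nonnegative amount to $q$, by the choice of $C_2$. Hence $q-q_0\geq h^{-1}e_1+e_0$, where
\[
e_1=H_kG_1-\sum_j(\phi_j^2+\tilde\phi_j^2),\qquad
e_0=\sum_j\{\phi_j,\tilde\phi_j\}+C_1H_k\bigl((1-\chi)x\cdot\xi\bigr)-v' .
\]
We have $e_1\geq(1-\chi_1^2)H_kG_1\geq0$. So $e_1$ can vanish only where $\chi_1=1$. At such a point $d\chi_1=0$ and $|x|<R$, and therefore $e_0>0$. By compactness, $h^{-1}e_1+e_0\geq0$ for $|x|\leq2R$ if $h$ is small. For $|x|\geq2R$ we have $e_0\geq C_1k-v'>0$. This proves the claim.

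Let $\tilde q=q_0+\chi_2(q-q_0)$. Here $\chi_2\geq0$ is bounded in $S(1)$, is supported in $\mathcal W$, and equals $1$ near the set in the statement. The Fefferman--Phong inequality, applied to $h\chi_2(q-q_0)$, completes the proof.
\end{proof}

For small $\delta>0$ let
\[
\Omega_\delta(t)=\{\Phi(t)\leq c_0-\delta,\ \tfrac14+\delta\leq k\leq1-\delta\}.
\]
We prove the following statement for $\nu=0,\mu,2\mu,\dots$ by induction. There is $N$ such that, for every $\delta>0$ and every family $c(t)$ that is bounded in $S(1)$ and supported in $\Omega_\delta(t)$,
\begin{equation}\label{ind}
|\jap{\Op(c(t))u(t),u(t)}|\leq Ch^\nu\norm{\jap{x}^Nu_0}^2,\qquad0\leq t\leq T .
\end{equation}
The case $\nu=0$ is clear. Assume \eqref{ind} for some $\nu$, and fix $\delta$.

Let $\Theta$ be nonincreasing, equal to $1$ on $(-\infty,c_0-2\delta/3]$ and to $0$ on $[c_0-\delta/3,\infty)$, with $\sqrt\Theta$ and $\sqrt{-\Theta'}$ smooth. Let $\psi$ be a smooth function supported in $[\frac14+\frac\delta3,1-\frac\delta3]$ and equal to $1$ on $[\frac14+\frac{2\delta}3,1-\frac{2\delta}3]$. Set
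\[
a=\sqrt{\Theta(\Phi)}\,\psi(k),\qquad b=\sqrt{-\Theta'(\Phi)}\,\psi(k).
\]
Then $(\pa_t+h^{-1}H_k)a^2=-b^2\tilde q$. In the following formulas, $c_1,c_2,c_3$ are bounded in $S(1)$ and supported in $\Omega_{\delta/3}(t)$, and we omit $O(h^\infty)$ remainders.

We have $H=h^{-2}\Op(k)+\tilde V$, where $\tilde V$ obeys the same bounds as $V$. On $\supp a$ we have $h\nabla\tilde V=O(h^\mu)$, and all higher derivatives of $\tilde V$ are bounded. The Weyl calculus gives
\begin{align*}
\pa_t\Op(a^2)+i[H,\Op(a^2)]&=-\Op(b^2\tilde q)+h^\mu\Op(c_1)\\
&=-\Op(b)\Op(\tilde q)\Op(b)+h^\mu\Op(c_2).
\end{align*}
The second equality holds because the terms with one Poisson bracket cancel in the symmetric product. By Lemma~\ref{melin}, the last expression is at most $h^\mu\Op(c_3)$. The induction hypothesis now yields
\[
\frac d{dt}\jap{\Op(a^2)u(t),u(t)}\leq Ch^{\nu+\mu}\norm{\jap{x}^Nu_0}^2 .
\]

At $t=0$ we use $G_1>c_0+\e$ and $\Psi\geq0$. They show that $|x|\geq c/h$ on $\supp a(0)$, with some $c>0$. Hence $\Op(a(0)^2)\jap{x}^{-N}=O(h^N)$ for every $N$. We increase $N$ if necessary and integrate in $t$. The difference $\Op(a)^2-\Op(a^2)$ has a symbol of size $h^2$ to which the induction hypothesis applies, so we obtain
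\[
\norm{\Op(a)u(t)}^2\leq Ch^{\nu+\mu}\norm{\jap{x}^Nu_0}^2 .
\]
If $c$ is supported in $\Omega_\delta(t)$, then $\Op(c)=\Op(a)\Op(c)\Op(a)+O(h^\infty)$. This proves \eqref{ind} for $\nu+\mu$.

Applying \eqref{ind} to $\Op(c)^*\Op(c)$, we find $\norm{\Op(c(t))u(t)}=O(h^\infty)$ for all such $c$. On compact sets, $\Phi=G_1-v't+O(h)$. Therefore $\WF(u(t))$ does not meet $\{G_1<G_--2\e+v't\}$. Since $G_1=G$ on $K$, and $\e$ and $v'$ are arbitrary, the first assertion follows.

If $t>(G_+-G_-)/v$, we can choose $\e$ and $v'$ so that $G_++\e<G_--2\e+v't$. The set above is then the whole phase space, and $u(t)$ is smooth. Our estimates also show that $\chi e^{-itH}\chi:L^2\to H^s$ is bounded for all $s$ and all $\chi\in C_0^\infty(\re^n)$, locally uniformly in $|t|>(G_+-G_-)/v$. By duality and interpolation, it is bounded from $H^{-s}$ to $H^s$ for all $s$. So $E$ is smooth in $(x,y)$, with locally uniform bounds. Smoothness in $t$ follows from the equation. \qed

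\subsection{Proof of Theorem~\ref{T2}}

We take the metric of Subsection~\ref{metric} with $\ell=T_*/4$. Theorem~\ref{T1} and Proposition~\ref{example} show that $E$ is smooth for $|t|>2\ell/v$, for every $v<1/2$. This proves (i).

For (ii) it suffices to consider $0\leq t_0<4\ell$. Choose $y_0$ such that $[y_0,y_0+t_0/2]\subset(-\ell,\ell)$. Over the interior of $P$,
\[
-W^{-1/4}\Delta_gW^{1/4}=D_r^2+(D_y-\e e^{-r}D_\theta)^2+\bigl(\tfrac14+\kappa|z|^2\bigr)D_\theta^2+|D_z|^2+U(z),
\]
where $U$ is smooth. Let $m$ be a large positive integer, and put $s=r-2$ and $\eta_0=m\e e^{-2}$. On multiples of $e^{im\theta}$, the first two terms act as
\[
L=D_s^2+(D_y-\eta_0e^{-s})^2 .
\]
For every real $\eta$, direct differentiation shows that
\[
\exp\bigl(i\eta y-(\eta-\tfrac12)s-\eta_0e^{-s}\bigr)
\]
solves $Lf=(\eta-\frac14)f$. For $\eta>1/2$ this is the ground state of a Morse potential. Since the eigenvalue is an affine function of $\eta$, superpositions do not disperse. A Gaussian superposition gives the exact solution
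\[
\psi_m=\exp\Bigl(\frac{it}8+\frac s2-\eta_0(e^{-s}-1)+i\eta_0\Xi-\sqrt m\,(\Xi-y_0)^2\Bigr),\qquad
\Xi=y-\frac t2+is,
\]
of $i\pa_t\psi_m=\frac12L\psi_m$. Its modulus is
\[
|\psi_m|=\exp\Bigl(\frac s2-\eta_0(e^{-s}-1+s)+\sqrt m\,s^2-\sqrt m\,(y-y_0-t/2)^2\Bigr).
\]
For $|s|\leq1$ and large $m$, this is at most $C\exp(-cms^2-\sqrt m(y-y_0-t/2)^2)$.

Let $\chi_3(r,y,z)$ be a cutoff supported in the interior of $P$ and equal to $1$ near the segment $\{r=2,\ y_0\leq y\leq y_0+t_0/2,\ z=0\}$. Put
\begin{gather*}
v_m(t)=c_m\chi_3W^{1/4}\,e^{im\theta-it\lambda_m}\,\psi_m\,e^{-\sqrt\kappa\,m|z|^2/2},\\
2\lambda_m=m^2/4+(n-3)\sqrt\kappa\,m+U(0),
\end{gather*}
where $c_m$ is chosen so that $\norm{v_m(0)}=1$. The constant $c_m$ grows polynomially in $m$, and $\norm{v_m(t)}\to1$ for $0\leq t\leq t_0$. In $(i\pa_t-H)v_m$, the cutoff produces an error $O(m^{-\infty})$, and $U(z)-U(0)$ produces an error $O(m^{-1/2})$ in $L^2$. By Duhamel's formula,
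\[
\norm{e^{-it_0H}v_m(0)-v_m(t_0)}\to0 .
\]
The functions $v_m(0)$ are orthonormal, and all $v_m(t)$ are supported in a fixed compact set. So $\chi e^{-it_0H}\chi$ is not compact if $\chi\in C_0^\infty(\re^n)$ equals $1$ on that set. In particular its kernel is not square integrable. \qed

\begin{rem}\label{moving}
If $n=3$, the term $U$ is absent, and the error is $O(m^{-\infty})$ in every Sobolev norm. Let $u_0=\sum m^{-1}v_m(0)$, the sum being over all large $m$. Then $u(t)-\sum m^{-1}v_m(t)$ is smooth for $0\leq t\leq t_0$. Hence the singular support of $u(t)$ is a nonempty subset of the circle $\{r=2,\ y=y_0+t/2\}$.
\end{rem}

\subsection{Motion of the guiding center}

We turn to the circle bundle $M\to\Sigma$. Fourier series along the fibers give $L^2(M)=\bigoplus_{m\in\ze}\cH_m$. On $\cH_m$ we have $H=\frac12(m^2+L_m)$, where $L_m\geq0$ is a magnetic Laplacian on a Hermitian line bundle over $\Sigma$. In oriented isothermal coordinates and a local trivialization, write $g_\Sigma=\gamma^{-1}(dx_1^2+dx_2^2)$ and $\vartheta=d\theta+A_1dx_1+A_2dx_2$. Then
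\[
L_m=\gamma(\Pi_1^2+\Pi_2^2),\qquad\Pi_j=D_{x_j}-mA_j,\qquad[\Pi_1,\Pi_2]=imb,\qquad b=B/\gamma .
\]
With $\Lambda=\Pi_1+i\Pi_2$ and $\bar\Lambda=\Pi_1-i\Pi_2$, we have
\begin{equation}\label{ladder}
\bar\Lambda\Lambda=\Pi_1^2+\Pi_2^2-mb,\qquad\Lambda\bar\Lambda=\Pi_1^2+\Pi_2^2+mb .
\end{equation}
Integrals without a measure are taken over $\Sigma$. Let $\cD^j$ be the space of finite sums of operators $c(x)\Pi_{i_1}\cdots\Pi_{i_l}$ with $l\leq j$, where $c$ is smooth, independent of $m$, and supported in a coordinate patch. For $\lambda\geq1$ and $0<\delta\leq1/2$, let $\cH_m(\lambda,\delta)$ be the spectral subspace of $L_m$ for the interval $[(1-\delta)\lambda,(1+\delta)\lambda]$.

\begin{lem}\label{basic}
{\rm (i)} If $\chi\in C_0^\infty(\{B\neq0\})$ is real, then for all $m$ and all smooth $u\in\cH_m$,
\[
|m|\int|B|\chi^2|u|^2\leq{\rm Re}\jap{\chi^2L_mu,u}+C_\chi\norm{u}^2 .
\]
{\rm (ii)} Let $Q\in\cD^j$ with $j\leq3$. If $|m|\leq C_0\lambda$ and $u\in\cH_m(\lambda,\delta)$, then $|\jap{Qu,u}|\leq C\lambda^{j/2}\norm{u}^2$, where $C$ depends only on $Q$ and $C_0$.
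\end{lem}

\begin{proof}
By a quadratic partition of unity, we may assume in (i) that $\chi$ is supported in a patch where $B$ has one sign. Positivity of the two operators in \eqref{ladder} gives $|m|\int|B||\chi u|^2\leq\jap{L_m\chi u,\chi u}$. The right side equals ${\rm Re}\jap{\chi^2L_mu,u}+\int|\nabla\chi|^2|u|^2$.

For (ii), let $\chi$ be any cutoff supported in a patch, and let $\norm{u}=1$. Then $\norm{\Pi_j\chi u}\leq C\lambda^{1/2}$. By \eqref{ladder}, the norms of $\bar\Lambda\Lambda\chi u$ and $\Lambda\bar\Lambda\chi u$ are $O(\lambda)$. In $L^2(dx)$ we have
\[
\norm{\Lambda\phi}^2=\norm{\bar\Lambda\phi}^2-2m\jap{b\phi,\phi}.
\]
Taking $\phi=\Lambda\chi u$ and $\phi=\bar\Lambda\chi u$, we get the same bound for $\Lambda^2\chi u$ and $\bar\Lambda^2\chi u$. This settles $j\leq2$. For $j=3$, move one factor to the other side of the inner product.
\end{proof}

Let $Y=X/|B|=J\nabla B/(2B^2)$. Its flow preserves $B$, and so it is complete on $\{B\neq0\}$. By Lemma~\ref{comm} in the Appendix, every $a\in C_0^\infty(\{B\neq0\})$ has a correction $\hat a$ such that
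\begin{equation}\label{gc}
\begin{gathered}
\hat a=a+m^{-1}Q_1+m^{-2}Q_2,\\
\frac i2[L_m,\hat a]=m^{-1}(Ya)L_m+m^{-1}R_1+m^{-2}R_3,
\end{gathered}
\end{equation}
with $Q_j,R_j\in\cD^j$. This yields an Egorov theorem that is valid for times of order one.

\begin{prop}\label{egorov}
Let $a\in C_0^\infty(\{B\neq0\})$ and $C_0,s_0>0$. Suppose $|m|\leq C_0\lambda$ and $1\leq\lambda\leq m^2$. Let $u\in\cH_m(\lambda,\delta)$ with $\norm{u}=1$, and put $w(t)=e^{-itL_m/2}u$. Then, for $|s|\leq s_0$,
\[
\Bigl|\int a\,|w(sm/\lambda)|^2-\int(a\circ\exp sY)\,|u|^2\Bigr|\leq C\Bigl(\delta+\frac{\sqrt\lambda}{|m|}\Bigr).
\]
The constant depends only on $a$, $C_0$ and $s_0$.
\end{prop}

\begin{proof}
Let $a_\tau=a\circ\exp(s-\tau)Y$, so that $\pa_\tau a_\tau=-Ya_\tau$. Write $\jap{Q}_\tau=\jap{Qw,w}$, with $w$ evaluated at $t=\tau m/\lambda$. By Lemma~\ref{basic}(ii),
\[
\jap{\hat a_\tau}_\tau=\jap{a_\tau}_\tau+O(\sqrt\lambda/|m|),
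\]
and the same holds with $\pa_\tau a_\tau$ in place of $a_\tau$. The map $a\mapsto\hat a$ is linear, so \eqref{gc} gives
\[
\frac d{d\tau}\jap{\hat a_\tau}_\tau
=\jap{(Ya_\tau)(\lambda^{-1}L_m-1)}_\tau+O\Bigl(\frac{\sqrt\lambda}{|m|}+\frac1{\sqrt\lambda}\Bigr).
\]
The first term is $O(\delta)$, and $1/\sqrt\lambda\leq C_0\sqrt\lambda/|m|$. We integrate from $0$ to $s$.
\end{proof}

\subsection{Proof of Theorem~\ref{T3}}

Put $\omega_0=\Sigma\setminus F$. The set $\omega$ is a union of fibers. Hence \eqref{obs} is equivalent to
\begin{equation}\label{obsm}
\norm{u}^2\leq C\int_0^T\!\!\int_{\omega_0}|w(t)|^2\,dt,\qquad w(t)=e^{-itL_m/2}u,\quad u\in\cH_m,
\end{equation}
with $C$ independent of $m$.

\medskip
\emph{Failure for $T<T_-$.} Choose $x_0$ such that $\exp tX(x_0)$ lies in the interior of $F$ for $0\leq t\leq T$, and let $B_0=|B(x_0)|$. Take coordinates centered at $x_0$ with $\gamma(0)=1$, and a trivialization in which
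\[
(A_1,A_2)=\tfrac12B(x_0)(-x_2,x_1)+O(|x|^2).
\]
Cut off the Gaussian $\exp(-mB_0|x|^2/4)$ near $0$ and normalize it. The result $u$ satisfies $\norm{(L_m-mB_0)u}=O(m^{1/2})$ as $m\to+\infty$. Projecting onto $\cH_m(mB_0,m^{-1/4})$ and normalizing again changes $u$ by $O(m^{-1/4})$. We thus obtain unit vectors in these spaces such that $|u|^2$ tends to the Dirac mass at $x_0$.

Let $0\leq a\leq1$ be supported in the interior of $F$ and equal to $1$ on the curve above. We apply Proposition~\ref{egorov} with $s=tB_0$. Since $\exp(tB_0Y)(x_0)=\exp tX(x_0)$, we find $\int a|w(t)|^2\to1$ uniformly on $[0,T]$. So the right side of \eqref{obsm} tends to $0$.

\medskip
Now let $T>T'>T_+$. We prove \eqref{obsm} in three steps. The last two follow the scheme of \cite{BLR,L}.

\medskip
\emph{Step 1: narrow spectral windows.} We claim that there are $\delta,\lambda_0,c_0>0$ such that
\begin{equation}\label{window}
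\int_0^{T'}\!\!\int_{\omega_0}|w(t)|^2\,dt\geq c_0\norm{u}^2
\qquad\text{for }m\in\ze,\ \lambda\geq\lambda_0,\ u\in\cH_m(\lambda,\delta).
\end{equation}
If not, there is a sequence of unit vectors $u\in\cH_m(\lambda,\delta)$, with $\lambda\to\infty$ and $\delta\to0$, along which the left side tends to $0$. We pass to subsequences freely.

Suppose first that $m/\sqrt\lambda$ stays bounded. Put $h=(\lambda+m^2)^{-1/2}$ and regard $u$ as a function on $M$. Let $\nu$ be a semiclassical measure of $e^{-itH}u$, averaged over $0\leq t\leq T'$. It is a probability measure on the unit cosphere bundle, and it vanishes over $\omega$. For a compactly supported symbol $a$, the time integral of the expectation of
\[
i[H,\Op(a)]=h^{-1}\Op(H_ka)+O(1)
\]
is bounded. So $\nu$ is invariant under the geodesic flow. On $\supp\nu$ the momentum along the fibers equals $\lim hm\in(-1,1)$. Thus $\supp\nu$ contains a geodesic which is not a fiber and which misses $\omega$. This contradicts the hypothesis.

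Suppose next that $\sqrt\lambda/|m|\to0$. Fix $\chi\in C_0^\infty(\{B\neq0\})$ with $0\leq\chi\leq1$ and $\chi=1$ on $F$. The time average of $\int\chi^2|w|^2$ tends to $1$. By Lemma~\ref{basic}(i), it follows that $|m|\leq C_0\lambda$. So Proposition~\ref{egorov} applies, and we may assume that $\lambda/m\to e$ with $0<|e|\leq\infty$.

Let $|e|=\infty$. The time averages of $|w(t)|^2$ converge to a probability measure supported in $F$. Proposition~\ref{egorov}, applied to each $w(t)$, shows that this measure is invariant under $\exp sY$, because $sm/\lambda\to0$. Then $F$ contains a complete integral curve of $X$, contrary to $T_+<\infty$.

Let $e$ be finite, and let $\nu_0$ be the weak limit of $|u|^2$. For $a\in C_0^\infty(\{B\neq0\})$, Proposition~\ref{egorov} gives
\begin{equation}\label{transport}
\int a|w(t)|^2\to\int a\circ\exp(etY)\,d\nu_0\quad\text{uniformly on }[0,T'] .
\end{equation}
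With $a=\chi^2$, this shows that $\supp\nu_0$ contains a point $x$ with $B(x)\neq0$. Dividing the inequality of Lemma~\ref{basic}(i) by $|m|$ and passing to the limit, we get
\[
|B(x)|\leq|e| .
\]
Taking $a\geq0$ supported in $\omega_0$ in \eqref{transport}, we see that $\exp(etY)(x)\in F$ for $0\leq t\leq T'$. Along this curve $eY=\pm(|e|/|B(x)|)X$. So an integral curve of $X$ stays in $F$ for a time at least $T'$. This contradiction proves \eqref{window}.

\medskip
\emph{Step 2: summing the windows.} Let $\varkappa\in C_0^\infty((0,T))$ satisfy $0\leq\varkappa\leq1$ and equal $1$ on an interval of length $T'$. Set
\[
\cA=\int\varkappa(t)\,e^{itL_m/2}\,1_{\omega_0}\,e^{-itL_m/2}\,dt .
\]
Integration by parts gives $\norm{[L_m,\cA]}\leq2\norm{\varkappa'}_{L^1}$.

Let $\lambda_j=(1+\delta/2)^{j-1}\lambda_1$, with $\lambda_1\geq\lambda_0$. There are real $\psi,\tilde\psi\in C_0^\infty(\re)$, depending only on $\delta$ and supported in $[1-\delta,1+\delta]$ and $[-1,2]$ respectively, such that the operators
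\[
\psi_0=\tilde\psi(L_m/\lambda_1),\qquad\psi_j=\psi(L_m/\lambda_j)\quad(j\geq1)
\]
satisfy $\sum_{j\geq0}\psi_j^2=1$. Writing $\psi$ and $\tilde\psi$ as Fourier integrals, we obtain $\norm{[\psi_j,\cA]}\leq C/\lambda_j$ for $j\geq1$, and $\norm{[\psi_0,\cA]}\leq C/\lambda_1$. Consequently
\[
\jap{\cA u,u}\geq\sum_{j\geq0}\jap{\cA\psi_ju,\psi_ju}-C_\delta\lambda_1^{-1}\norm{u}^2 .
\]
Put $c_1=\min(c_0,T'/2)$, and fix $\lambda_1$ so large that $C_\delta/\lambda_1\leq c_1/2$. By \eqref{window}, for all $m$,
\begin{equation}\label{compact}
\jap{\cA u,u}\geq\frac{c_1}2\norm{u}^2-c_1\norm{\psi_0u}^2+\jap{\cA\psi_0u,\psi_0u}.
\end{equation}
By Lemma~\ref{basic}(i), the mass of $e^{-itL_m/2}\psi_0u$ in $F$ is at most $C\lambda_1|m|^{-1}\norm{\psi_0u}^2$. For large $|m|$ the last term of \eqref{compact} is therefore at least $c_1\norm{\psi_0u}^2$. This proves \eqref{obsm} uniformly, for all but finitely many $m$.

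\medskip
\emph{Step 3: the remaining $m$.} For fixed $m$ the operator $\psi_0$ is compact. By \eqref{compact}, it is enough to show that the space
\[
\mathcal N_T=\{u\in\cH_m\mid w=0\text{ on }(0,T)\times\omega_0\}
\]
is zero. The same inequality shows that $\mathcal N_{T''}$ is finite dimensional for every $T''>T_+$.

Let $u\in\mathcal N_T$ and $T_+<T''<T$. For small $t>0$, the quotients $(w(t)-u)/t$ belong to $\mathcal N_{T''}$. They converge in the norm $\norm{(1+L_m)^{-1}\cdot}$, and hence in $\mathcal N_{T''}$. So $L_mu\in\mathcal N_{T''}$ for all such $T''$, and $L_m$ preserves $\mathcal N_T$. If $\mathcal N_T\neq0$, it contains an eigenfunction of $L_m$ that vanishes on $\omega_0$. This is impossible by unique continuation. \qed

\subsection{Proof of Corollary~\ref{C}}

(i) Choose a point where $B\neq0$ and $\nabla B\neq0$. Choose $a\in C_0^\infty(\{B\neq0\})$ with $Ya=1$ near this point. Let $F$ be a small closed disc centered there. Then $T_->0$. Also $T_+<\infty$, because $Xa=|B|$ on $F$. It remains to check the hypothesis on geodesics.

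Along a geodesic, the momentum $\sigma$ along the fibers and the horizontal speed $p$ are constant, and $p>0$ unless the geodesic is a fiber. Multiplied by $m^2$, formula \eqref{gc} is an identity between differential operators on $M$, with $m=D_\theta$. Taking principal symbols, we obtain a function $a+O(p/|\sigma|)$, for $p\leq|\sigma|$, whose derivative along the flow is
\[
\frac{p^2}\sigma\bigl(Ya+O(p/|\sigma|)\bigr).
\]
So there is $c>0$, independent of the radius of $F$, such that no geodesic with $0<p\leq c|\sigma|$ stays over $F$.

If $p>c|\sigma|$, the projection of the geodesic to $\Sigma$ has geodesic curvature $|\sigma B|/p\leq\max|B|/c$. If $F$ is small enough, the squared distance from its center is uniformly convex along such a curve in $F$. So the curve leaves $F$, and Theorem~\ref{T3} applies.

\medskip
(ii) By Fourier series in $z$, we may assume $n=3$. Here $B=\e\cos x$ and $F=[a,b]\times[c,d]$. On $F$ we have $X=-\frac12(\sgn\e)\tan x\,\pa_y$, so that
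\[
T_+=T_-=2(d-c)\cot a .
\]

Geodesics with $\sigma=0$ project to straight lines, and these leave $F$. Suppose that a geodesic with $\sigma\neq0$ stays over $F$. With $\xi=\dot x$ and $w=\dot y$, we have $\dot\xi=\sigma Bw$ and $\dot w=-\sigma B\xi$. Hence
\[
\frac d{dt}\Bigl(y-\frac\xi{\sigma B}\Bigr)=\frac{B'\xi^2}{\sigma B^2}.
\]
Since $B'\neq0$ on $F$, it follows that $\int\xi^2\,dt<\infty$. As $\dot\xi$ and $\ddot\xi$ are bounded, $\xi$ and $\dot\xi$ tend to $0$ as $t\to\infty$. Then the constant $\xi^2+w^2$ is zero, and the geodesic is a fiber. Theorem~\ref{T3} completes the proof. \qed

\appendix
\section{Appendix}

\begin{lem}\label{comm}
For $a\in C_0^\infty(\{B\neq0\})$ there are $Q_1,R_1\in\cD^1$, $Q_2\in\cD^2$ and $R_3\in\cD^3$ such that \eqref{gc} holds for all $m\neq0$. Their coefficients are linear differential expressions in $a$.
\end{lem}

\begin{proof}
By a fixed partition of unity, we may assume that $a$ is supported in one patch. Write $\pa=\pa_1-i\pa_2$, $\bar\pa=\pa_1+i\pa_2$, $\Delta=\pa\bar\pa$ and $\Pi^2=\Pi_1^2+\Pi_2^2$. For a function $c$ we have $[\Lambda,c]=-i\bar\pa c$ and $[\bar\Lambda,c]=-i\pa c$. Together with \eqref{ladder}, this gives
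\begin{align*}
[L_m,c]&=-i\gamma\bigl((\pa c)\Lambda+(\bar\pa c)\bar\Lambda\bigr)-\gamma\Delta c,\\
[L_m,\Lambda]&=m\gamma(-2b\Lambda+i\bar\pa b)+i(\bar\pa\gamma)\Pi^2,\\
[L_m,\bar\Lambda]&=m\gamma(2b\bar\Lambda-i\pa b)+i(\pa\gamma)\Pi^2 .
\end{align*}
Let
\[
Q_1=p\Lambda+\tilde p\bar\Lambda,\qquad p=-\frac{i\,\pa a}{2b},\qquad\tilde p=\frac{i\,\bar\pa a}{2b}.
\]
In $[L_m,a+m^{-1}Q_1]$, the terms $m^0\Lambda$ and $m^0\bar\Lambda$ cancel. We rewrite $\bar\Lambda\Lambda$ and $\Lambda\bar\Lambda$ by \eqref{ladder}. The scalar terms of order $m^0$ then add up to
\[
-\gamma\Delta a+i\gamma\bigl(\bar\pa(bp)-\pa(b\tilde p)\bigr)=0 .
\]
The coefficient of $m^{-1}\Pi^2$ is
\[
-i\gamma^2\bigl(\bar\pa(p/\gamma)+\pa(\tilde p/\gamma)\bigr)
=-i\gamma^2\,\frac{\pa_1B\,\pa_2a-\pa_2B\,\pa_1a}{B^2}=-2i\gamma\,Ya .
\]
Therefore, modulo $m^{-1}\cD^1$,
\[
[L_m,a+m^{-1}Q_1]=-2im^{-1}(Ya)L_m-im^{-1}\gamma\bigl((\pa p)\Lambda^2+(\bar\pa\tilde p)\bar\Lambda^2\bigr).
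\]
Modulo $m\cD^1+\cD^3$, we have
\[
[L_m,c\Lambda^2]=-4m\gamma bc\Lambda^2,\qquad[L_m,c\bar\Lambda^2]=4m\gamma bc\bar\Lambda^2 .
\]
So the choice
\[
Q_2=-\frac{i\,\pa p}{4b}\,\Lambda^2+\frac{i\,\bar\pa\tilde p}{4b}\,\bar\Lambda^2
\]
removes the terms in $\Lambda^2$ and $\bar\Lambda^2$. Multiplying by $i/2$, we obtain \eqref{gc}.
\end{proof}

\end{document}
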